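# Fully Dynamic Disjoint Paths in Subpolynomial Time via Local Sparsifiers

Claude

*Autonomous unpublished manuscript*

For every fixed $k$, we give a data structure for an arbitrary undirected graph that changes by edge insertions and deletions. Given any $k$ pairs of vertices, it decides whether they can be joined by vertex-disjoint paths. Updates and queries take $n^{o(1)}$ expected amortized time, and every answer is correct. The same holds for edge-disjoint paths. To our knowledge, no published algorithm for general graphs beats recomputation from scratch, even for $k=2$.

The proof is by vertex sparsification. Its core is a *local sparsifier* for disjoint paths: a compressed copy of the graph that changes little when further vertices become terminals.

## 1 Introduction

The $k$-Disjoint Paths problem asks whether given pairs $(s_1,t_1),\dots,(s_k,t_k)$ can be joined by vertex-disjoint paths. It is the central algorithmic problem of graph minor theory. For fixed $k$, Robertson and Seymour [RS95] solved it in cubic time. This was improved to quadratic time by Kawarabayashi, Kobayashi and Reed [KKR12], and to almost-linear time by Korhonen, Pilipczuk and Stamoulis [KPS24].

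Much less is known when the graph changes. The case $k=1$ is dynamic connectivity, which takes polylogarithmic time [HLT01]. For $k\ge2$ the answer also depends on topology, since two paths may be forced to cross in a planar part of the graph.

In this paper we study data structures that start from an empty graph on $n$ vertices and support the following operations.

- **Insert**$(u,v)$: add the edge $uv$.
- **Delete**$(u,v)$: remove the edge $uv$.
- **Linked**$(s_1,t_1,\dots,s_k,t_k)$: for $2k$ distinct vertices, report whether there are vertex-disjoint $s_i$–$t_i$ paths, $i=1,\dots,k$.

### 1.1 Our Results

**Theorem 1.1.** *For every fixed $k$, there is a randomized data structure for general undirected graphs that supports Insert, Delete and Linked in $n^{o(1)}$ expected amortized time. Its answers are always correct.*

The answers reveal nothing about the random choices, so the bound also holds against an adversary who sees them. The algorithm uses finite tables that depend on $k$, and we do not estimate this dependence.

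**Corollary 1.2.** *The same bounds hold for $k$ edge-disjoint paths.*

*Proof.* Replace each vertex by $k$ copies, and each edge $uv$ by a vertex adjacent to all copies of $u$ and $v$. Ask to link the $i$-th copy of $s_i$ to the $i$-th copy of $t_i$. ∎

### 1.2 Our Techniques

We build on the main idea of Goranci's thesis [Gor19]: vertex sparsifiers that can be composed, and that accept new terminals cheaply, yield dynamic algorithms. The thesis applies this to resistances, distances and cuts, and [CGHPS20] develops its fully dynamic form. For disjoint paths the difficulty is to construct such a sparsifier. We do so in three stages.

1. **Minor-free graphs.** Baste, Sau and Thilikos [BST23] found linear-size representatives for minor containment. We show that they preserve disjoint paths too, even when the surrounding graph has large clique minors. We then apply them in overlapping layers, so that each input edge influences few replacements.
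2. **General graphs in polynomial time.** We cut the graph until its terminals cannot be divided by small separations. Each part is then either minor-free up to flaps with small boundary, or has a clique minor well connected to its terminals. In the second case, one constant-size gadget per terminal suffices.
3. **Almost-linear time.** We maintain a partition of the edges into expanders with respect to vertex cuts. Large expanders contain large clique minors, so stage 2 is needed only on small pieces.

**Related Work.** On graphs of bounded treewidth, the problem is solved by dynamic treewidth [KMNPS23, Kor25]. For general graphs, the closest results are dynamic $c$-edge connectivity [JS21], which also combines expanders with vertex sparsifiers, and dynamic planarity testing [HR20]. Compressing the pieces of a separator decomposition goes back to [EGIS96].

We adapt several known ideas. These are unbreakable sets [KT11, CCHPP16], multiplicative weights over graph decompositions [AKPW95, Räc08], flow-based pruning [SW19] on several levels [NSW17, GRST21], and local flows computed on a growing region [VGM16].

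**Organization.** Section 2 states the sparsifier theorem, and Section 3 derives Theorem 1.1 from it. Section 4 collects facts on clique minors. Sections 5–7 carry out the three stages.

## 2 Preliminaries

Constants may depend on $k$. All graphs have $O(n^3)$ edges. The notation $\hat O(\cdot)$ hides a factor $n^{o(1)}$ that is independent of the parameter $K$ used below.

**Graphs.** We allow loops and parallel edges and identify a graph with its edge set. Thus $|P|$ counts edges, and $V(P)$ is the set of their ends.

A *split* of $P$ is a partition into two edge sets. Its *order* is the number of vertices they share. For $A\subseteq P$ and a set $T$ of terminals, the *boundary* of $A$ is
$$\partial_{P,T}A=V(A)\cap\big(V(P\setminus A)\cup T\big).$$
A split of $A$ of order $\lambda$ raises the sum of boundary sizes by at most $2\lambda$.

A *separation* is a pair $(V_1,V_2)$ covering the vertices, with no edge between $V_1\setminus V_2$ and $V_2\setminus V_1$. Its order is $|V_1\cap V_2|$. An *$X$-bridge* is either an edge with all ends in $X$, or the set of edges incident with a component of $P-X$. Its *attachments* are its vertices in $X$.

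A *$K_t$-model* consists of $t$ disjoint, connected, pairwise adjacent *branch sets*. It is *rooted at* $\Gamma$ if $t=|\Gamma|$ and each branch set contains one vertex of $\Gamma$.

**Vertex Sparsifiers.** A *request* of size $p$ consists of $p$ pairs formed from $2p$ distinct *roots*. It is *linked* if disjoint paths join the pairs. A *context* for graphs $P,Q$ and a vertex set $B$ is a graph $F$, possibly with isolated vertices, that shares with $P\cup Q$ only vertices of $B$.

**Definition 2.1.** We write $P\approx_BQ$ if, for every context $F$, the graphs $P\cup F$ and $Q\cup F$ link the same requests of size at most $k$ with roots in $F$.

This relation is transitive. It is also *composable*. Suppose that $\partial_{P,T}A\subseteq B$, that $A\approx_BA'$, and that $A'$ meets $V(P\setminus A)\cup T$ only in $B$. Then $P\approx_T(P\setminus A)\cup A'$, because $P\setminus A$ can be made part of the context.

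**Definition 2.2.** A *local sparsifier* of $(G,T)$ receives edges of $G$ one at a time; we call this *removing* them. It maintains a graph $S$, on vertices of $G$ and new vertices, such that
$$G\setminus U\approx_{T\cup V(U)}S,$$
where $U$ is the set of removed edges. Its *recourse* is the number of edges ever put into $S$, including the initial ones.

**Theorem 2.3.** *Let $K\ge2$ be an integer and let $G$ have $m$ edges. Then $(G,\emptyset)$ has a randomized local sparsifier with $|S|=O(m)$ at all times. For any fixed sequence of $u$ removals, its expected recourse is $\hat O(m/K+u)$ and its total time is $\hat O((m+u)K^{O(1)})$.*

**Known Results.** We use the following.

- **(R1)** [RS95, KPS24] Testing a request of constant size, and finding a $K_t$-model for constant $t$, take $m^{1+o(1)}$ time.
- **(R2)** [RS95, Section 5] Consider a vertex set $\Gamma$ and a $K_t$-model with $t\ge3|\Gamma|$. Suppose no separation $(V_1,V_2)$ of order less than $|\Gamma|$ has $\Gamma\subseteq V_1$ and a branch set in $V_2\setminus V_1$. Then there is a clique model rooted at $\Gamma$.
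- **(R3)** [Mar06, CLL09] There are at most $4^p$ *important* $x$–$y$ vertex separators of size at most $p$. For every $x$–$y$ separator of size at most $p$, the component of $x$ is contained in the component of $x$ for one of these.
- **(R4)** [AST90, Mad67] A vertex-weighted $K_t$-minor-free graph on $N$ vertices has a set of $O(t^{3/2}\sqrt N)$ vertices whose deletion leaves components of at most half the total weight. It can be found in polynomial time. Simple $K_t$-minor-free graphs have degeneracy bounded in terms of $t$.
- **(R5)** [BST23, Theorem 31 of the arXiv version] Consider simple graphs with a common labelled boundary $B\ne\emptyset$ on which they induce the same graph. Two of them are *$h$-equivalent* if gluing any third one along $B$ yields the same minors with at most $h$ vertices and $h$ edges. A $K_q$-minor-free graph with the fewest vertices in its class has $O_{q,h}(|B|)$ vertices.
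- **(R6)** [CGLNPS20] On a set of $N=O(n^3)$ elements, the following game has a deterministic strategy with $\rho=O(\log n)$ rounds and time $\hat O(N)$. In each round the strategy names disjoint sets $E_1,E_2$ with $|E_1|\le|E_2|$, and receives an arbitrary matching of $E_1$ into $E_2$. At the end, every set $A$ with $|A|\le N/2$ is left by at least $\psi|A|$ matching edges, where $\psi=n^{-o(1)}$.
- **(R7)** [BCK+23] Maximum flows with polynomially bounded integer capacities can be computed deterministically in $m^{1+o(1)}$ time.

**Lemma 2.4.** *If $|B|=O(1)$, a graph $Q\approx_BP$ with $O(|B|)$ edges can be computed in polynomial time.*

*Proof.* The *profile* of $P$ is the set of simple graphs $M$ on $B$ for which $P$ has internally disjoint paths, one joining the ends of each edge of $M$, with no inner vertex in $B$. A linkage in $P\cup F$ meets $P$ in such a system, so equal profiles imply $\approx_B$. Compute the profile by (R1), giving each path private copies of its ends. Then look it up in a finite table. For $B=\emptyset$ take the empty graph. ∎

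**Lemma 2.5.** *Let $P$ be $K_t$-minor-free, $t\ge4$, with nonnegative edge weights, none above $2/3$ of the total. In polynomial time we can find a split of order $O(t^{3/2}\sqrt{|P|})$ in which both sides have at least $1/3$ of the weight.*

*Proof.* Subdivide every edge, put its weight on the new vertex, and apply (R4). Replace each new vertex in the separator by the ends of its edge, and call the result $X$. Every $X$-bridge has at most $2/3$ of the weight. If one has at least $1/3$, take it as one side. Otherwise collect bridges until $1/3$ is reached. ∎

## 3 From Local Sparsifiers to a Fully Dynamic Algorithm

In this section we prove Theorem 1.1, assuming Theorem 2.3.

**Data Structure.** Add a set $Z$ of $2k$ extra vertices. We maintain graphs $G_0=G,G_1,\dots,G_L$, where the changes to $G_{i+1}$ are computed from the changes to $G_i$.

Level $i$ works in phases. A phase starts by building a local sparsifier $S$ of a snapshot of $G_i$, using fresh randomness. If the snapshot has $m$ edges, the phase lasts for $\lfloor m/K\rfloor+1$ updates of $G_i$. We keep a set $F$ of explicit edges, initially empty, and put $G_{i+1}=S\cup F$. When the phase ends, all edges of $G_{i+1}$ are deleted.

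**Handling Updates.** To *release* a snapshot edge, we remove it from the local sparsifier and add it to $F$, unless this was done before. To release a snapshot vertex, we release its first snapshot edge.

At the start of a phase we release the snapshot vertices in $Z$. To insert an edge, we release those of its ends that lie in the snapshot and add the edge to $F$. To delete an edge, we release it if it lies in the snapshot and then take it out of $F$.

**Handling Queries.** We join the vertices of $Z$ to the $2k$ query vertices by a matching. We test the corresponding request on $Z$ in $G_L$ by (R1), and then delete the matching.

**Correctness.** Every snapshot vertex in $V(F)\cup Z$ is an end of a removed edge. By composability $G_i\approx_ZG_{i+1}$, and so $G_0\approx_ZG_L$.

**Running Time.** Condition on the randomness that determines $G_0,\dots,G_i$. Then the removals at level $i$ are fixed, so Theorem 2.3 applies. The quantity $m/K$ is at most a constant times the length of the preceding phase, and $m\le2|G_i|+2$ throughout the phase.

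Hence, for some $\gamma=n^{o(1)}$ independent of $K$, an update of $G_i$ causes at most $\gamma$ updates of $G_{i+1}$ and takes time $\gamma K^{O(1)}$, amortized and in expectation. Moreover,
$$\mathbb E|G_{i+1}|\le\gamma\,(\mathbb E|G_i|/K+1).$$

We may assume $\gamma\ge2$. Put $K=\lceil2^{\sqrt{\log n\log\gamma}}\rceil$ and $L=\lceil4\log n/\log K\rceil$. For large $n$ we have $K\ge\gamma^2$, and so $\mathbb E|G_L|=O(\gamma)$. Always $|G_i|\le2^{O(L)}n^2\le n^3$, as assumed in Section 2. In particular, testing $G_L$ takes expected time $\hat O(\gamma)$. The total expected amortized time is
$$\hat O\big(L\gamma^{L}K^{O(1)}\big)=n^{o(1)}.\qquad∎$$

## 4 Useful Properties of Clique Minors

A separation $(V_1,V_2)$ *isolates* a clique model from a set $Z$ if $Z\subseteq V_1$ and some branch set lies in $V_2\setminus V_1$. Every branch set that avoids $V_1\cap V_2$ then lies there too. Such a separation is *tight* if it has minimum order and, subject to that, minimum $|V_2|$. A tight separation can be found by one flow computation per branch set.

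Let $K(\Gamma)$ be the complete graph on $\Gamma$ with a loop at each vertex. The first lemma is the irrelevant vertex argument for clique minors from [RS95].

**Lemma 4.1.** *Let $(V_1,V_2)$ be tight for a $K_t$-model, let $\Gamma=V_1\cap V_2$, and suppose $t\ge4|\Gamma|+2$. Let $Q$ be the set of edges with an end in $V_2\setminus V_1$. Then $Q$ contains a clique model rooted at $\Gamma$. So does $Q-f$, for any edge $f$ with both ends in $V_2\setminus V_1$.*

*Proof.* At least $3|\Gamma|$ branch sets lie in $V_2\setminus V_1$ and avoid the ends of $f$. If (R2) does not apply to them, the graph in question has a separation $(W_1,W_2)$ of order less than $|\Gamma|$ that isolates them from $\Gamma$.

If no deleted edge crosses it, then $(V_1\cup W_1,W_2)$ contradicts the minimality of the order. Otherwise add to the first side the end of $f$ in $W_2$. The order is now at most $|\Gamma|$ and $W_2\subsetneq V_2$, again a contradiction. ∎

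In particular, $Q$ and $Q-f$ are both equivalent to $K(\Gamma)$ over $\Gamma$, for requests of any size. Subpaths through them can be replaced by clique edges, and clique edges can be routed through the rooted model.

**Pockets and Hubs.** A *pocket* is a nonempty connected vertex set $D$ with $|N(D)|\le2k$. It is *remote* from a clique model if $N[D]$ misses some branch set. In that case $N[D]$ misses all but at most $2k$ of them. Let $\mathrm{Hub}(W)$ consist of $k$ new vertices, each adjacent to all of $W$. Put $\kappa=2k\cdot4^{2k}$.

**Lemma 4.2.** *If $X$ is a union of pockets with a common vertex $x$, then $|N(X)|\le\kappa$.*

*Proof.* Add a vertex $y$ adjacent to every vertex outside $X$. Each $v\in N(X)$ is adjacent to one of the pockets, say $D$, and $N(D)$ separates $x$ from $y$. By (R3), $D$ lies in the component of $x$ for an important separator. That component cannot contain $v$, which is adjacent to $y$. So $v$ belongs to the important separator. ∎

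**Lemma 4.3.** *Let $P$ have terminals $T$ and a $K_t$-model with $t\ge8k+2$. Let $P^\circ\subseteq P$ and $\partial_{P,T}P^\circ\subseteq W\subseteq V(P)$. If no remote pocket meets both $T$ and $W$, then*
$$P\approx_T(P\setminus P^\circ)\cup\mathrm{Hub}(W).$$

*Proof.* Fix a context $F$ and a request with root set $Z$, and put $G=P\cup F$. Suppose a path of a linkage in $G$ uses $P^\circ$. Its first and last vertices in $V(P^\circ)$ lie in $W$, so we can shortcut it through its own hub.

For the converse, take a tight separation of $G$ isolating the model from $Z$. It exists and its separator $\Gamma$ has size at most $2k$, since $(Z,V(G))$ is a candidate. Let $X$ be the union of the components of $G-\Gamma$ that meet $Z$.

A vertex of $P$ in $X$ lies in a component of $P-\Gamma$ that meets $T$. This component is a remote pocket, so $X\cap W=\emptyset$. A linkage in the graph with hubs therefore consists of edges of $G$ incident with $X$ and of subpaths between vertices of $\Gamma$. By Lemma 4.1, these subpaths can be rerouted in $G$. ∎

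**Lemma 4.4.** *Fix $b$ and let $q=4b+2$. Given $(P,T)$, write $\partial=\partial_{P,T}$. In polynomial time we can do one of the following.*

*(a) Conclude that $P$ has a $K_q$-model that no separation of order at most $b$ isolates from $T$.*

*(b) Find disjoint nonempty edge sets $Q\subseteq P$, called flaps, with $|\partial Q|\le b$ and $Q\approx_{\partial Q}K(\partial Q)$, such that replacing every flap $Q$ by $K(\partial Q)$ gives a $K_q$-minor-free graph $P^*$.*

*Proof.* Start with no flaps. While $P^*$ has a $K_q$-model, look for a tight separation $(V_1,V_2)$ isolating it from $T$.

Suppose it exists and $\Gamma=V_1\cap V_2$ has size at most $b$. Take all edges with an end in $V_2\setminus V_1$, together with the remaining edges of the cliques $K(\partial Q)$ they belong to. Those remaining edges lie inside $\Gamma$. By minimality of the order, the boundary of this edge set is exactly $\Gamma$. Replace the set by $K(\Gamma)$.

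The new flap consists of the original edges in this set and the flaps of the absorbed cliques. By Lemma 4.1 and composability, it is equivalent to $K(\Gamma)$. The graph $P^*$ loses vertices. Up to loops and parallel edges, it remains a minor of $P$ in which each vertex belongs to its own branch set.

Now suppose no such separation exists, and lift the model to $P$. An isolating separation of $P$ would induce one of $P^*$ of no larger order: put each vertex on the sides that its branch set meets. So (a) holds. ∎

## 5 Local Sparsifiers for Minor-Free Graphs

**Theorem 5.1.** *Fix $q\ge4$. Every $K_q$-minor-free graph $P$ with $m\ge2$ edges and terminals $T$ has a randomized local sparsifier with $|S|=O(m)$. For $u$ fixed removals, its expected recourse is $2^{O(\sqrt{\log m})}(|T|+u+1)$. Initialization and each removal take time $m^{O(1)}$.*

### 5.1 Static Sparsifiers

Let $d\ge q$ bound the degeneracy of simple $K_q$-minor-free graphs. Put
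$$p=\max(k,d+1),\qquad t=q+8p+2,\qquad h=t+2p.$$
Write $P\equiv_BQ$ if, for every context $F$, the graphs $P\cup F$ and $Q\cup F$ have the same minors among $K_4,\dots,K_h$. This relation is transitive and composable. It ignores loops, and it preserves $K_q$-minor-freeness.

**Lemma 5.2.** *If $P$ is $K_q$-minor-free and $P\equiv_BQ$, then in every context they link the same requests of size at most $p$. In particular, $P\approx_BQ$.*

*Proof.* Suppose a request with root set $Z$ is linked in $P\cup F$. Delete edges of $F$ for as long as this remains true.

We claim that $P\cup F$ is now $K_t$-minor-free. Otherwise take a tight separation isolating a $K_t$-model from $Z$. Its order is at most $2p$, so $V_2\setminus V_1$ contains a $K_q$-model. Hence it contains both ends of an edge $f\in F$. By Lemma 4.1 the request stays linked without $f$, a contradiction. It follows that $Q\cup F$ is $K_t$-minor-free as well.

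Let $J$ be the complete graph on $Z$ and $h-|Z|$ new vertices, minus the edges joining the requested pairs. The linkage gives a $K_h$ minor in $P\cup F\cup J$. So $Q\cup F\cup J$ has a $K_h$-model.

Suppose a branch set avoided $V(J)$. Then every branch set would meet $Z$ or lie in $(Q\cup F)-Z$, giving $h\le2p+t-1$. So each branch set contains exactly one vertex of $J$. The two branch sets of a requested pair then contain a path of $Q\cup F$ joining that pair, and these paths are disjoint. The other direction is symmetric. ∎

The next lemma is a weighted form of Frederickson's division [Fre87].

**Lemma 5.3.** *Let $P$ be $K_q$-minor-free with terminals $T$, and let $s\ge3$. Suppose the edges have weights in $[1,s^2/2]$ with sum at most $M$. In polynomial time we can partition $P$ into $O(M/s^2+|T|/s+1)$ regions, each of weight at most $s^2$ and boundary size $O(s)$.*

*Proof.* Let $c\ge1$ be such that Lemma 2.5 splits $y$ edges with order at most $c\sqrt y$.

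First split regions of weight above $s^2$, for as long as there are any. This leaves at most $3M/s^2+1$ regions. The split regions with weight in $((3/2)^is^2,(3/2)^{i+1}s^2]$ are disjoint, so their orders sum to $O((2/3)^{i/2}M/s)$. The boundary sizes therefore sum to at most $|T|+O(M/s)$.

Next split regions with more than $9cs$ boundary vertices. For this, each boundary vertex puts weight one on one incident edge. Suppose a region with boundary size $\beta$ ends as $j\ge2$ regions. Each has boundary size at least $3cs$, and these sizes sum to at most $\beta+2csj$. Hence $j\le\beta/(cs)$. ∎

**Lemma 5.4.** *For a $K_q$-minor-free graph $P$ and a set $B$, a graph $\mathrm{Red}(P,B)\equiv_BP$ with $O(|B|+1)$ edges can be computed in polynomial time.*

*Proof.* Subdividing all edges twice makes $P$ and any context simple, with $B$ independent. It does not affect the minors $K_4,\dots,K_h$. So existence follows from (R5) with parameter $h^2$ and from bounded degeneracy. If $B$ is empty, we add an isolated boundary vertex first.

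To compute such a graph, apply Lemma 5.3 with unit weights and a large constant $s$. Replace each region using a finite table. The result has $O(|P|/s+|B|+s)\le|P|/4+O(|B|+1)$ edges. Repeat until the size is $O(|B|+1)$. ∎

We also need a standard count of bridges. For a vertex set $X$, call an $X$-bridge *wide* if it has more than $d$ attachments. A *cell* is either one wide bridge, or the union of all bridges with a given attachment set of size at most $d$.

**Lemma 5.5.** *In a $K_q$-minor-free graph, the number of cells and their total number of attachments are $O(|X|+1)$.*

*Proof.* Single edges give $O(|X|)$ attachment sets. For each other attachment set choose one bridge, and process these bridges in turn. If a bridge has two nonadjacent attachments, contract it so as to join them. This happens at most $d|X|$ times. The remaining attachment sets are cliques of a $d$-degenerate graph on $X$, so there are at most $2^d|X|+1$ of them.

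Now contract the interior of each chosen bridge to a vertex. This gives a simple bipartite minor with $O(|X|+1)$ vertices, and hence $O(|X|+1)$ edges. Finally, fewer than $q$ wide bridges share an attachment set, since $K_{q,q}$ has a $K_q$ minor. ∎

### 5.2 Reductions and Their Cones

A *reduction* of $(P,T)$ is a sequence of *steps*. Step $\nu$ replaces a set $I_\nu$ of edges of the current graph by a set $O_\nu$ of new edges. Let $B_\nu$ be the current boundary of $I_\nu$. We require that $I_\nu\approx_{B_\nu}O_\nu$, that $B_\nu\subseteq V(O_\nu)$, and that all other vertices of $O_\nu$ are new.

Step $\nu'$ *depends on* $\nu$ if $I_{\nu'}\cap O_\nu\ne\emptyset$. The *cone* of an edge $e\in P$ consists of the step that consumes $e$, if there is one, and all steps that depend on it directly or indirectly. Put
$$\mathrm{cost}(e)=\sum_{\nu\in\mathrm{cone}(e)}(|I_\nu|+|O_\nu|).$$

**Lemma 5.6.** *A reduction gives a local sparsifier. Its recourse is at most the size of the final graph plus the costs of the removed edges.*

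*Proof.* Let $S$ be the result of applying to $P\setminus U$ the steps outside the cones of $U$. Removing $e$ undoes only steps in its cone, which gives the bound on the recourse.

It remains to check that each retained step $\nu$ is valid. Its input is present, because the cones are closed under dependence. Let $v\in V(I_\nu)\setminus B_\nu$, so $v\notin T$. Suppose $v$ is incident with an edge $f\notin I_\nu$ that is present at this moment or lies in $U$.

In the full reduction, $f$ was consumed before $\nu$, by a step $\nu_1$ that is now omitted. Since $v$ survived $\nu_1$, it lies in $B_{\nu_1}$ and has an edge in $O_{\nu_1}$. That edge is consumed no later than $\nu$. Repeating this argument gives a chain of dependencies from $\nu_1$ to $\nu$, so $\nu$ is omitted too. This is a contradiction. Composability now gives $P\setminus U\approx_{T\cup V(U)}S$. ∎

### 5.3 Making Cones Small

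A region with $s^2$ edges shrinks to $O(s)$ edges, and the next division has about one boundary vertex per $s$ edges. So a typical compressed region is cut only $O(1)$ times. The next lemma makes this precise for any weighting of the edges.

**Lemma 5.7.** *Let $w$ be a probability distribution on the edges of $P$. In polynomial time we can find a reduction with $\sum_\nu(|I_\nu|+|O_\nu|)=O(m)$, final size at most $g(|T|+1)$, and $\sum_ew(e)\,\mathrm{cost}(e)\le g$. Here $g=2^{O(\sqrt{\log m})}$.*

*Proof.* Let $C$ be a large constant, and put
$$s=\max\big(2C,\lceil2^{\sqrt{\log m}}\rceil\big),\qquad m_j=C^jm/s^j,\qquad\beta_j=C^js^{j+1}/m.$$
We perform rounds $j=0,1,\dots$ while $m/s^j\ge s^2(|T|+1)$. An original edge is *dormant* in round $j$ if $w(e)>s^{j+1}/m$. There are at most $m/s^{j+1}$ such edges, and the round leaves them alone. The other current edges form a graph $A_j$.

*Invariant.* We have $|A_j|\le m_j$, and $A_j$ is partitioned into *batches*. A batch is either a single edge or has a *spine*. A spine is a vertex set that is connected by edges of the batch and contains an end of each of them. Every vertex lies in at most $d$ spines. Each batch has a *load* of at most $\beta_j$, and the loads sum to at most $m_j\beta_j/s=C^{2j}$.

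In the first round in which an original edge $e$ is not dormant, it enters as a single-edge batch of load $w(e)$. So the invariant holds for $j=0$.

*Division.* Let $T_j$ consist of $T$ and the ends of dormant edges. Then $|T_j|\le3m_j/s$. For each batch, of load $\mu$ say, give one edge the weight $1+s\mu/\beta_j$ and the others weight one. The total weight is at most $2m_j$, so Lemma 5.3 divides $(A_j,T_j)$ into $O(m_j/s^2)$ regions.

Divide each region into cells with respect to its boundary. Write $\partial=\partial_{A_j,T_j}$. Each cell $Q$ has $|Q|\le s^2$ and $|\partial Q|=O(s)$. By Lemma 5.5,
$$\sum_Q(|\partial Q|+1)=O(m_j/s).\tag{1}$$

Let $\mu(Q)$ be the total load of the batches that meet $Q$. Those contained in $Q$ have total load at most $s\beta_j$, by the weight bound on regions. Any other batch meeting $Q$ has a spine vertex in $\partial Q$, so there are at most $d|\partial Q|$ of them. Therefore
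$$\mu(Q)=O(s\beta_j),\qquad\sum_Q\mu(Q)\le C^{2j}+d\beta_j\sum_Q|\partial Q|=O(C^{2j}).\tag{2}$$

*Replacement.* The incidence graph between wide cells and their attachments is a simple minor of $A_j$. Orient it with out-degrees at most $d$, and let $Z_Q$ be the set of out-neighbours of the wide cell $Q$. Each vertex lies in $\partial Q\setminus Z_Q$ for at most $d$ wide cells.

Every cell is replaced in one step. A cell that is not wide becomes $\mathrm{Red}(Q,\partial Q)$ with loops at $\partial Q$. This graph has $O(1)$ edges, and each forms a batch.

For a wide cell, start from $\mathrm{Red}(Q,\partial Q)$ with loops at $\partial Q\setminus Z_Q$. These vertices lie in one component of $Q-Z_Q$. By Lemma 5.2, they also lie in one component of the new graph minus $Z_Q$. (To forbid $z\in Z_Q$, pair it with a pendant neighbour in the context.) This component is the spine of a batch consisting of all edges incident with it.

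The remaining edges $Q'$ meet this batch and $\partial Q$ only in $Z_Q$. Replace them by $\mathrm{Red}(Q',Z_Q)$ with loops at $Z_Q$, which gives $O(1)$ single-edge batches.

In both cases the output has $O(|\partial Q|+1)$ edges and $O(1)$ batches. We give each of these batches the load $\mu(Q)$.

*Analysis.* At most $m_j/s$ original edges enter for the next round. Each has load at most $s\beta_j$, and their loads sum to at most one. The constants in (1) and (2) do not depend on $C$ or $s$. So the invariant is restored if $C$ is large enough. All current graphs are $K_q$-minor-free, since every step preserves $\equiv$.

By induction, $\mu(Q)$ is at least the total weight of the original edges whose cone contains the step for $Q$. There are $J\le\log_sm\le\sqrt{\log m}$ rounds, and each step has size $O(s^2)$. By (2), the weighted cost is $O(s^2JC^{2J})$. The final size is at most $2m_J\le2C^Js^2(|T|+1)$. The total size of the steps is $O(\sum_jm_j)=O(m)$. ∎

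*Proof of Theorem 5.1.* Let $D=O(m)$ bound all costs, and put $\tau=\lceil D\log_2m\rceil$. Apply Lemma 5.7 a total of $\tau$ times, starting from unit weights and normalizing them for each call. After each call, multiply the weight of $e$ by $1+\mathrm{cost}(e)/D$.

The total weight grows by a factor of at most $1+g/D$ per call. Since $2^x\le1+x$ on $[0,1]$, every edge satisfies
$$2^{\sum_i\mathrm{cost}_i(e)/D}\le m\exp(g\tau/D).$$
So its average cost over the $\tau$ reductions is at most $2g+1$. Choose one of them uniformly at random and apply Lemma 5.6. ∎

## 6 Local Sparsifiers for General Graphs in Polynomial Time

**Theorem 6.1.** *Every $(P,T)$ has a randomized local sparsifier with $|S|=O(|P|)$ and expected recourse $\hat O(|T|+u)$ for $u$ fixed removals. Initialization and each removal take time $|P|^{O(1)}$.*

In this section $\partial=\partial_{P,T}$, where $P$ includes the removed edges. Thus $\partial A$ depends only on the edge set $A$. We call its elements the *terminals* of $A$.

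We say that $A$ is *breakable* if, for some set $X$ of at most $\kappa$ vertices, the components of $A-X$ form two groups with more than $3\kappa$ terminals each. This can be tested in polynomial time, and it gives a split of order at most $\kappa$. If $A$ is not breakable, then for every vertex set $D$ of $A$,
$$|N(D)|\le\kappa\ \Longrightarrow\ D\text{ or }V(A)\setminus N[D]\text{ has at most }3\kappa\text{ terminals}.\tag{3}$$

### 6.1 Clique Blocks

Call $A$ a *clique block* if it has more than $10\kappa$ terminals, is not breakable, and satisfies Lemma 4.4(a) with $b=4\kappa$. A pocket of $A$ is *light* if it has at most $3\kappa$ terminals.

Every remote pocket $D$ is light. Otherwise (3) shows that $(N[D]\cup\partial A,\,V(A)\setminus D)$ has order at most $4\kappa$, and this separation isolates the model from $\partial A$.

For a vertex $v$, let $D_v$ be the union of the light pockets containing $v$. It may be empty. Let $E_v$ be the set of edges of $A$ incident with $D_v$. These sets can be computed in polynomial time. Say that a terminal $y$ *influences* a terminal $x$ if $D_y$ meets $N[D_x]\cup\{x\}$.

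**Lemma 6.2.** *In a clique block, each $D_v$ has at most $\kappa$ neighbours and at most $3\kappa$ terminals. Each vertex lies in $D_x$ for at most $3\kappa$ terminals $x$. Each terminal influences, and is influenced by, $O(1)$ terminals.*

*Proof.* Add the light pockets containing $v$ one at a time. By Lemma 4.2, each partial union has at most $\kappa$ neighbours. By induction it has at most $6\kappa$ terminals, so more than $3\kappa$ terminals lie outside its closed neighbourhood. By (3) it has at most $3\kappa$ terminals.

The second claim follows because $v\in D_x$ if and only if $x\in D_v$.

If $y$ influences $x$, then $y\in D_x$ or the connected set $D_y$ meets $N(D_x)\cup\{x\}$. Likewise, $x\in D_y$ or $D_x$ meets $N(D_y)$. The first two claims bound both numbers. ∎

Fix an order of all vertices. For a terminal $x$, let $F_x=E_x\setminus\bigcup_{y<x}E_y$, where $y$ ranges over terminals. Put $B_x=\partial F_x\cup N(D_x)$. Each vertex of $B_x$ lies in $N(D_x)$, or is a terminal in $D_x$, or lies in $N(D_y)$ for some $y$ that influences $x$. So $|B_x|=O(1)$.

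The block has $k$ hubs. The *gadget* of $x$ has two parts:

- the sparsifier of $(F_x,B_x)$ from Lemma 2.4;
- edges from the hubs to those vertices of $N(D_x)\cup\{x\}$ that lie in no $D_y$ with $y\in\partial A$.

Apply Lemma 4.3 with $P^\circ=A\setminus\bigcup_xE_x$, and then use composability. This shows that the union of the gadgets is equivalent to $A$ over $\partial A$.

**Lemma 6.3.** *Let $A'\subseteq A$ be clique blocks that use the same hubs, and let $X=V(A')\cap V(A\setminus A')$. All but $O(|X|)$ gadgets of $A'$ are gadgets of $A$.*

*Proof.* Call a terminal $y$ of either block *affected* if $y\in X$, or if $D_y$ meets $X$ in either block. By Lemma 6.2 there are $O(|X|)$ of these.

A connected set that meets $V(A')$ and avoids $X$ has the same incident edges and the same terminals in both blocks. So an unaffected $y\in V(A')$ has the same $D_y$ and $E_y$ in both. For an unaffected $y\notin V(A')$, the set $D_y$ avoids $V(A')$.

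The gadget of $x$ is determined by these sets for $x$ and for the terminals that influence it. It can therefore change only if $x$ is affected, or is influenced in one of the two blocks by an affected terminal. Lemma 6.2 bounds the number of such $x$. ∎

### 6.2 Proof of Theorem 6.1

**Data Structure.** We partition $P\setminus U$ into blocks, and $S$ is the union of their representations. To *settle* an edge set $A$, we use the first rule that applies. Initially we settle $P$.

1. If $|\partial A|\le10\kappa$, then $A$ is a *narrow* block, represented by Lemma 2.4.
2. If $A$ is breakable, split it and settle both sides.
3. Apply Lemma 4.4 to $(A,\partial A)$ with $b=4\kappa$. In case (a), $A$ is a clique block, represented by its gadgets. In case (b), $A$ is a *flat* block, represented by the local sparsifier of $(A^*,\partial A)$ from Theorem 5.1.

**Handling Removals.** Let the removed edge $e$ lie in block $A$.

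- If $A$ is narrow or a clique block, settle $A-e$. If both $A$ and the largest resulting block are clique blocks, the latter inherits the hubs and all unchanged gadgets.
- If $A$ is flat and $e$ lies in no flap, remove $e$ from its local sparsifier.
- If $A$ is flat and $e$ lies in a flap $Q$, remove the $O(1)$ edges of $K(\partial Q)$ from its local sparsifier. Then take $Q$ out of $A$ and settle $Q-e$.

What remains of a flat block is never settled again.

**Correctness.** Each representation is equivalent to its block over a set containing the block's boundary. For flat blocks this uses the equivalence of each remaining flap with its clique. A vertex shared by two representations belongs to both of these sets. Composability gives $P\setminus U\approx_{T\cup V(U)}S$.

The edge sets of the graphs $A^*$ have total size $O(|P|+u)=O(|P|)$. Indeed, each edge of $A^*$ is a real edge, or belongs to the clique of a current flap or of one of at most $u$ expelled flaps. Hence $|S|=O(|P|)$.

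**Recourse.** Consider $\sum\max(|\partial A|-3\kappa,0)$ over the blocks that are not flat. It starts at no more than $|T|$. It rises by $O(1)$ per removal, and falls by at least $\kappa$ whenever rule 2 is used. So rule 2 is used $O(|T|+u)$ times.

Consequently, narrow blocks contribute $O(|T|+u)$ edges in total. The boundary sizes of all flat blocks, taken at their creation, also sum to $O(|T|+u)$. The partition evolves independently of the random choices. By Theorem 5.1, flat blocks contribute $\hat O(|T|+u)$ in expectation.

For clique blocks we use the potential $\Phi=\sum|\partial A|\log_2(2|A|)$, again over the blocks that are not flat. The initial settling costs $O(|T|)$ and leaves $\Phi=O(|T|\log n)$. Suppose a removal produces blocks $A_1,\dots,A_j$, with $A_1$ the largest.

- If they come from a narrow block or a flap, their boundary sizes sum to $O(j)$. They cost $O(j)$ and raise $\Phi$ by $O(j\log n)$.
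- If they come from a clique block, then $A_1$ needs $O(j)$ new gadgets by Lemma 6.3. The others need at most $\sum_{i\ge2}|\partial A_i|$. Each of them has at most half the edges of the old block, so $\Phi$ changes by at most $O(j\log n)-\sum_{i\ge2}|\partial A_i|$.

The values $j$ sum to $O(|T|+u)$. So clique blocks contribute $O((|T|+u)\log n)$. ∎

## 7 Local Sparsifiers in Almost-Linear Time

### 7.1 Maintaining Expanders

Let $Y$ be an edge set and $\Delta$ a vertex set. The pair $(Y,\Delta)$ is *$\phi$-expanding* if
$$|\partial_{Y,\Delta}A|\ge\phi|A|\quad\text{for all }A\subseteq Y\text{ with }|A|\le|Y|/2.$$
In that case, so is $(Y',\Delta')$ whenever $Y'\subseteq Y$ and $\Delta'\supseteq\partial_{Y,\Delta}Y'$. We call $Y$ a *$\phi$-expander* if $(Y,\emptyset)$ is $\phi$-expanding.

**Lemma 7.1.** *For some $\phi=1/\hat O(K)$, we can deterministically refine a partition of the $m$ edges of $G$ by successive splits, so that the following holds after initialization and after each removal. Every removed edge is a block of its own, and every block is a $\phi$-expander. Over $u$ removals, the orders of the splits sum to $\hat O(m/K+u)$, and the time is $\hat O((m+u)K^{O(1)})$.*

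We first show how to shrink the set $\Delta$.

**Lemma 7.2.** *Let $(Y,\Delta)$ be $\phi$-expanding, with $\phi,\varepsilon\in(0,1]$. In time $\hat O(|\Delta|/(\varepsilon\phi^2))$ we can find $A\subseteq Y$ and vertex sets $\Gamma,\Delta'$ such that $(Y\setminus A,\Delta')$ is $\phi/4$-expanding and*
$$|A|\le3|\Delta|/\phi,\quad|\Gamma|\le|\Delta|,\quad|\Delta'|\le\varepsilon|\Delta|,\quad\partial_{Y,\Delta}(Y\setminus A)\subseteq\Gamma\cup\Delta'.$$

*Proof.* Let $C=\lceil2/\phi\rceil$. We grow a set of *explored* edges, initially empty, and keep a maximum flow in it. The vertices of $\Delta$ are sources, and every vertex has capacity $C$. Every explored edge can carry any amount and can absorb one unit. We always augment the previous flow using (R7), so an edge that has absorbed its unit stays *full*.

Represent each vertex by an entry node and an exit node. Let $I$ be the set of vertices whose exit is reachable in the residual network. Let $\Gamma$ be the set of those for which only the entry is reachable. Let $A$ be the set of explored edges with an end in $I$. These edges are full, and $\Delta\cup V(A)\subseteq I\cup\Gamma$. The flow value is
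$$C|\Gamma|+|A|\le C|\Delta|.$$

Let $\Delta'$ be the set of vertices in $I$ that have an unexplored edge. If $|\Delta'|>\varepsilon|\Delta|$, explore one more edge at each of them and repeat.

A vertex triggers exploration only when all its explored edges are full. It then lies in $\Delta$ or on a full edge. Hence at most $4C|\Delta|$ edges are ever explored, and there are $O(C/\varepsilon)$ repetitions. At the end, $\partial_{Y,\Delta}(Y\setminus A)\subseteq\Gamma\cup\Delta'$.

Each vertex of $\Gamma$ sends $C$ units to distinct edges, along paths in $Y\setminus A$. Take $B\subseteq Y\setminus A$ with at most half of its edges, and let $\lambda=|\partial_{Y\setminus A,\Delta'}B|$. The flow shows that $C|\Gamma\cap V(B)|\le|B|+C\lambda$. Therefore
$$\phi|B|\le\lambda+|\Gamma\cap V(B)|\le2\lambda+\phi|B|/2.\qquad∎$$

*Proof of Lemma 7.1.* Put $\ell=\lceil\sqrt{\log n}\rceil$, and let $b=2^{O(\ell)}$ be an integer with $b^\ell\ge m$. With $\psi\le1$ and $\rho$ from (R6), put
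$$\varepsilon=\frac1{3b(\ell+1)},\qquad\phi_j=\frac{\psi}{\rho K4^j},\qquad\phi=\phi_\ell,\qquad\eta=\frac{\phi}{52\rho}.$$

**Decomposition.** To *decompose* an edge set $P$, play the game (R6) on its edges. In each round, route as many units as possible from $E_1$ to $E_2$, one per edge, with vertex capacity $K$.

If more than $\eta|P|$ units cannot be routed, a minimum cut gives a split of some order $\lambda$ whose sides both have more than $K\lambda+\eta|P|$ edges. We perform this split and recurse. Charging the smaller side shows that these orders sum to $O(|P|\log n/K)$. The recursion has depth $O(\log n/\eta)$.

Otherwise we complete each matching arbitrarily. At the end of the game, let $D$ be the set of edges involved in unrouted pairs, so $|D|\le2\rho\eta|P|$. Put $Y=P\setminus D$ and $\Delta_0=V(D)$. A routed pair leaving $A\subseteq Y$ passes through $\partial_{Y,\Delta_0}A$, and each vertex carries at most $\rho K$ such pairs. So $(Y,\Delta_0)$ is $\phi_0$-expanding. We make $Y$ a block, and split off $D$ to be decomposed. Initially we decompose $G$.

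**Pruning.** Each block $Y$ keeps sets $\Delta_0\supseteq\dots\supseteq\Delta_\ell$ such that $(Y,\Delta_j)$ is $\phi_j$-expanding. *Step $j$* does the following.

- Apply Lemma 7.2 to $(Y,\Delta_{j-1})$, split off $A$, and decompose $A$.
- For every $i<j$, replace $\Delta_i$ by $(\Delta_i\setminus\Delta_{j-1})\cup\Gamma\cup\Delta'$. This enlarges it by at most $|\Delta'|$.
- Set $\Delta_j=\Delta'$.

A new block runs steps $1,\dots,\ell$. At its $r$-th removal, it splits off the edge and adds its ends to every $\Delta_j$. It then runs, in increasing order, all steps $j$ for which $b^{\ell-j}$ divides $r$.

We claim that $|\Delta_j|\le3b^{\ell-j}$ always holds. This is clear for $j=0$. For $j\ge1$ we use induction on time, which shows that step $i$ has $|\Delta'|\le b^{\ell-i}/(\ell+1)$. Since $\Delta_j$ was last set, there have been at most $b^{\ell-j}$ removals, and at most $b^{i-j}$ runs of each step $i>j$. Summing these contributions proves the claim. In particular, step $\ell$ leaves $\Delta_\ell$ empty, so $Y$ is a $\phi$-expander.

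**Accounting.** When a block is created from $P$, the set $D$ and the initial steps split off at most $26\rho\eta|P|/\phi=|P|/2$ edges. Their total order is $O(|P|/K)$.

Over all later steps, the sizes $|\Delta_{j-1}|$ sum to at most $3b\ell u=\hat O(u)$. These steps split off $\hat O(Ku)$ edges, with total order $\hat O(u)$.

Let $M$ be the total size of the sets submitted for decomposition, not counting the recursion on sparse splits. Then $M\le m+M/2+\hat O(Ku)$. The total order is $\hat O(M/K+u)=\hat O(m/K+u)$, and the time is $\hat O((M+u)K^{O(1)})$. ∎

### 7.2 Proof of Theorem 2.3

Here $\partial=\partial_{G,\emptyset}$, where $G$ includes the removed edges. We run Lemma 7.1 and put $\sigma=\lceil2k/\phi\rceil$.

A pocket of a block $Y$ is *small* if at most $\sigma$ edges of $Y$ are incident with it. The *closure* of $x$ in $Y$ is the set of edges incident with small pockets containing $x$. It can be found in time $\sigma^{O(1)}$. To do so, grow a connected set from $x$, and branch on whether the next neighbour joins the set or is one of its at most $2k$ excluded neighbours.

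Put $t=\sigma+8k+2$. By Lemma 2.5, a $K_t$-minor-free $\phi$-expander has $O(t^3/\phi^2)$ edges. Choose $R=\sigma^{O(1)}$ larger than this bound and than the size of any closure.

**Data Structure.** Each block $Y$ has a *core* $Y^\circ\subseteq Y$. Initially the only block is $G$, and it is its own core. The edges outside the cores are partitioned into *pieces*, which never change.

When a block splits, its core splits accordingly. Then, for each shared vertex $x$ and each of the two sides, the core edges in the closure of $x$ in that side become a new piece. When a block has at most $R$ edges, its whole core becomes a piece.

Every piece $P$ has at most $R$ edges and is represented by Theorem 6.1 with terminals $\partial P$. A removed edge is a block of its own, so it lies in a piece, and we pass the removal to that piece. Every core is represented by $\mathrm{Hub}(\partial Y^\circ)$.

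**Correctness.** In every block $Y$, a small pocket that meets $\partial Y$ has no incident core edge. This follows by induction over the splits. If the pocket contains a shared vertex of the last split, its edges have just left the core. Otherwise it was already such a pocket in the parent block.

A block with a nonempty core is an expander with more than $R$ edges, so it has a $K_t$-model. For a remote pocket $D$, at least $t-2k$ branch sets avoid $N[D]$. So more than $\sigma$ edges are not incident with $D$, and expansion forces $D$ to be small. Lemma 4.3 now gives
$$Y\approx_{\partial Y}(Y\setminus Y^\circ)\cup\mathrm{Hub}(\partial Y^\circ).$$
Composing these replacements, and then those of the pieces, gives $G\setminus U\approx_{V(U)}S$. Also $|S|=O(m)$.

**Recourse.** Cores and pieces form a partition of $G$ that is refined by splits. By Lemma 4.2, cutting off a closure has order at most $\kappa$. There are two closures per shared vertex, so the total order of these splits is $\Lambda=\hat O(m/K+u)$.

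The boundary sizes of the pieces sum to at most $2\Lambda$. By Theorem 6.1, the pieces contribute expected recourse $\hat O(\Lambda+u)$.

When a core splits, its larger side inherits the hubs. The number of new hub edges is then $O(|\partial A|)$, where $A$ is the smaller side. Consider the potential $\sum|\partial A'|\log_2(2|A'|)$ over all nonempty cores and pieces $A'$. It starts at zero, and a split of order $\lambda$ changes it by at most $2\lambda\log_2(2m)-|\partial A|$. So hubs contribute $O(\Lambda\log n)$.

**Running Time.** We store adjacency lists for each block and core, and at a split we move the smaller side. This takes $\hat O(m)$ time in total. The closures take time $\hat O(\Lambda\sigma^{O(1)})$, and the pieces take time $\hat O((m+u)R^{O(1)})$. Together with Lemma 7.1, the total is $\hat O((m+u)K^{O(1)})$. ∎

## 8 Conclusion

We showed that, for every fixed $k$, disjoint paths queries in a fully dynamic general graph can be answered in subpolynomial expected amortized time. The main tool was a local sparsifier that treats minor-free parts by layered replacements and parts with large clique minors by hubs.

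Several questions remain open. Randomness enters only when a reduction is chosen in Theorem 5.1. A single reduction in which every edge has small cost would make the whole algorithm deterministic. We also do not know whether worst-case or polylogarithmic update time is possible. Finally, it would be interesting to report the paths themselves, in time close to their length.

## References

- [AKPW95] N. Alon, R. Karp, D. Peleg, D. West. A graph-theoretic game and its application to the $k$-server problem. *SIAM J. Comput.*, 1995.
- [AST90] N. Alon, P. Seymour, R. Thomas. A separator theorem for graphs with an excluded minor and its applications. *STOC*, 1990.
- [BCK+23] J. van den Brand, L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva, A. Sidford. A deterministic almost-linear time algorithm for minimum-cost flow. *FOCS*, 2023.
- [BST23] J. Baste, I. Sau, D. Thilikos. Hitting minors on bounded treewidth graphs. IV. An optimal algorithm. *SIAM J. Comput.*, 2023. arXiv:1907.04442.
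- [CCHPP16] R. Chitnis, M. Cygan, M. Hajiaghayi, M. Pilipczuk, M. Pilipczuk. Designing FPT algorithms for cut problems using randomized contractions. *SIAM J. Comput.*, 2016.
- [CGHPS20] L. Chen, G. Goranci, M. Henzinger, R. Peng, T. Saranurak. Fast dynamic cuts, distances and effective resistances via vertex sparsifiers. *FOCS*, 2020.
- [CGLNPS20] J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. *FOCS*, 2020.
- [CLL09] J. Chen, Y. Liu, S. Lu. An improved parameterized algorithm for the minimum node multiway cut problem. *Algorithmica*, 2009.
- [EGIS96] D. Eppstein, Z. Galil, G. Italiano, T. Spencer. Separator based sparsification I. *J. Comput. Syst. Sci.*, 1996.
- [Fre87] G. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. *SIAM J. Comput.*, 1987.
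- [Gor19] G. Goranci. *Dynamic Graph Algorithms and Graph Sparsification: New Techniques and Connections.* PhD thesis, 2019. arXiv:1909.06413.
- [GRST21] G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. *SODA*, 2021.
- [HLT01] J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
- [HR20] J. Holm, E. Rotenberg. Fully-dynamic planarity testing in polylogarithmic time. *STOC*, 2020.
- [JS21] W. Jin, X. Sun. Fully dynamic $s$-$t$ edge connectivity in subpolynomial time. *FOCS*, 2021.
- [KKR12] K. Kawarabayashi, Y. Kobayashi, B. Reed. The disjoint paths problem in quadratic time. *J. Combin. Theory B*, 2012.
- [KMNPS23] T. Korhonen, K. Majewski, W. Nadara, M. Pilipczuk, M. Sokołowski. Dynamic treewidth. *FOCS*, 2023.
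- [Kor25] T. Korhonen. Dynamic treewidth in logarithmic time. arXiv:2504.02790.
- [KPS24] T. Korhonen, M. Pilipczuk, G. Stamoulis. Minor containment and disjoint paths in almost-linear time. *FOCS*, 2024.
- [KT11] K. Kawarabayashi, M. Thorup. The minimum $k$-way cut of bounded size is fixed-parameter tractable. *FOCS*, 2011.
- [Mad67] W. Mader. Homomorphieeigenschaften und mittlere Kantendichte von Graphen. *Math. Ann.*, 1967.
- [Mar06] D. Marx. Parameterized graph separation problems. *Theor. Comput. Sci.*, 2006.
- [NSW17] D. Nanongkai, T. Saranurak, C. Wulff-Nilsen. Dynamic minimum spanning forest with subpolynomial worst-case update time. *FOCS*, 2017.
- [Räc08] H. Räcke. Optimal hierarchical decompositions for congestion minimization in networks. *STOC*, 2008.
- [RS95] N. Robertson, P. Seymour. Graph minors XIII. The disjoint paths problem. *J. Combin. Theory B*, 1995.
- [SW19] T. Saranurak, D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. *SODA*, 2019.
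- [VGM16] N. Veldt, D. Gleich, M. Mahoney. A simple and strongly-local flow-based method for cut improvement. *ICML*, 2016.
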